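\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Hy}{\mathbf H}
\newcommand{\Sp}{\mathbf S}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title{Mixed 3-manifolds are virtually conformally flat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed mixed $3$-manifold has a finite covering with a flat conformal structure. With theorems of Goldman and Kapovich, this shows that a closed orientable prime $3$-manifold is finitely covered by a conformally flat manifold exactly when it is modelled neither on Nil nor on Sol. This is the existence part of a conjecture of Kapovich.
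\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By the geometrization theorem, the JSJ tori cut a closed prime $3$-manifold into hyperbolic and Seifert pieces. The geometries of the pieces do not fit together, but one can hope for a global structure with a larger group. A \emph{flat conformal structure} is an atlas with values in $\Sp^3$ whose transition maps are M\"obius transformations, or equivalently a conformal class of locally conformally flat metrics. The geometries $\Sp^3$, $\R^3$, $\Hy^3$, $\Sp^2\times\R$ and $\Hy^2\times\R$ provide such structures, and connected sums inherit them \cite{Kul}. On the other hand, Goldman \cite{Go1} proved that closed Nil and Sol manifolds have none.

Gromov, Lawson and Thurston \cite{GLT}, Kuiper \cite{Kui} and Kapovich \cite{K1} found flat conformal structures on non-trivial circle bundles over surfaces of large genus; see also \cite{Lu}. Kapovich showed in \cite{K1} that their existence is sensitive to finite coverings, and he proved the following. \emph{Let $M$ be a closed Haken manifold with non-solvable fundamental group, in which no hyperbolic piece is glued to a hyperbolic or a Euclidean piece. Then a finite covering of $M$ has a flat conformal structure, which is moreover uniformizable}, that is, a quotient of a domain of $\Sp^3$ by a Kleinian group. He conjectured that the restriction on the gluings is unnecessary; see \cite{K1} and the survey \cite{K2}.

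Call a closed irreducible $3$-manifold \emph{mixed} if its JSJ decomposition is non-trivial and has a hyperbolic piece. Our main result is

\begin{theorem}\label{main}
Every closed mixed $3$-manifold has a finite covering which carries a flat conformal structure.
\end{theorem}

\begin{remark}
Apart from Kapovich's theorem, this is elementary for doubles of cusped hyperbolic manifolds, where the shapes of the cusps agree across each torus. We know of no earlier result for arbitrary gluings of hyperbolic pieces.
\end{remark}

Theorem \ref{main} supplies the missing case of the virtual existence problem:

\begin{question}\label{question}
Which closed prime $3$-manifolds are finitely covered by a conformally flat manifold?
\end{question}

\begin{corollary}\label{prime}
A closed prime $3$-manifold has a conformally flat finite covering if and only if it is modelled neither on Nil nor on Sol.
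\end{corollary}

\begin{corollary}\label{sum}
Every closed $3$-manifold without Nil or Sol prime summands has a conformally flat finite covering.
\end{corollary}

\begin{remark}
Kapovich's conjecture also asks that the structure be uniformizable. We do not prove this: our structures are obtained by grafting, and we have no control of the discreteness of their holonomy.
\end{remark}

After a preliminary step, the coverings that we use are cyclic. Theorem \ref{main} follows from

\begin{theorem}\label{cyclic}
Let $M$ be a closed mixed $3$-manifold. There are a finite covering $N$ of $M$, an epimorphism $\phi\colon\pi_1N\to\Z$ and an integer $q_0\geq1$ such that the $q$-fold cyclic covering $N_q$ defined by $\phi$ has a flat conformal structure for every sufficiently large multiple $q$ of $q_0$.
\end{theorem}

The plan of the proof has parallels in the work of Derbez and Wang \cite{DW} on the Seifert volume, continued in \cite{DLW}. They construct a flat connection on a piece from a Dehn filling of that piece, put it in a normal form along the tori, and extend it in a finite covering where Euler numbers are too small to be an obstruction. We apply this last idea to flat connections with values in the M\"obius group. Dehn fillings and Seifert pieces of large genus also underlie Kapovich's construction.

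A flat conformal structure is a flat connection together with a transverse section, so two new difficulties arise between hyperbolic pieces. First, the cusps have different shapes. We deform both until their holonomies differ by two full turns around an axis in $N_q$. Second, both deformed pieces then face this axis, so they cannot be joined directly. We graft them along quasi-Fuchsian surfaces that run into the cusps. This adds loops to the boundary tori, and the looped tori do cobound a conformally flat product. Grafting is borrowed from the theory of complex projective structures \cite{Go2}.

Section \ref{2} recalls developing maps and their deformations, and fixes the normal forms. Section \ref{3} puts coordinates on the JSJ tori and constructs $N$ and $\phi$. Section \ref{4} builds the local structures and glues them.

All manifolds are orientable. We refer to \cite{He}, \cite{JS} and \cite{Th1} for $3$-manifolds. Below, a \emph{structure} means a flat conformal structure.

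\section{Flat conformal structures and normal forms}\label{2}

\subsection{Gluing and deforming}
The main reference for this subsection is \cite[\S I.1.7]{CEG}.

A structure on $V$ is given by a holonomy representation $\rho$ and a $\rho$-equivariant local diffeomorphism $D\colon\widetilde V\to\Sp^3$, the developing map. If $V$ has boundary, the structure is defined on a slightly larger open manifold, and the boundary need only be $C^1$. Let $G={\rm SO}_0(4,1)$ be the group of orientation preserving M\"obius transformations. We allow orientation reversing ones as transition maps.

Two structures can be glued along boundary tori when, after composing one developing map with a M\"obius transformation, the tori have the same developing map and holonomy and the manifolds lie on opposite sides. The diffeomorphism type of the result depends only on the induced isomorphism between the fundamental groups of the tori.

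We use the Ehresmann--Thurston principle in a relative form.

\begin{lemma}\label{ET}
Let $(D,\rho)$ define a structure on an open manifold $V$, with $\rho$ taking values in $G$. Let $K\subset V_0\subset V$ be compact, and let $U$ be a neighbourhood of $K$. Let $\rho_k\to\rho$, and let $D'_k$ be $\rho_k$-equivariant maps defined over $U$ which converge to $D$ in $C^1$ on compact sets. Then, for large $k$, there are $\rho_k$-equivariant local diffeomorphisms $D_k$ over a fixed neighbourhood of $V_0$ which converge to $D$ and equal $D'_k$ over a fixed neighbourhood of $K$.
\end{lemma}

\begin{proof}
Near $V_0$, the flat $\Sp^3$-bundles of the $\rho_k$ can be identified with that of $\rho$ so that the horizontal distributions converge. Then $D$ and $D'_k$ are sections of one bundle. Interpolate between them along short geodesics of the fibers, using a cut-off function supported in $U$ and equal to $1$ near $K$. The resulting sections converge to $D$ in $C^1$. Hence they are eventually transverse to the horizontal distributions.
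\end{proof}

\subsection{Normal forms on tori}
Let $E=(\C\times\R)\setminus\{0\}\subset\Sp^3$. The group $\C$ acts conformally on $E$ by
$$z\cdot(x,h)=(e^zx,|e^z|h).$$
Let $p(\lambda,\beta)=(e^{i\lambda}\cos\beta,\sin\beta)$ be the point of the unit sphere $\Sp^2\subset E$ with longitude $\lambda$ and latitude $\beta$. The words north, south, east and west refer to these coordinates.

Fix $w\in\C$ with $\Re w>0$. Each $z\in\C$ can be written uniquely as $z=tw+i\lambda_w(z)$ with $t$ and $\lambda_w(z)$ real, and
\begin{equation}\label{lambda}
\lambda_w(wz)=\frac{|w|^2}{\Re w}\Im z,\qquad \lambda_w(2\pi i)=2\pi .
\end{equation}
The map $\R\times\Sp^2\to E$, $(t,p)\mapsto(tw)\cdot p$, is a diffeomorphism. In these coordinates, $t_0w+iL$ adds $t_0$ to $t$ and rotates $\Sp^2$ eastward by the angle $L$.

Let $T$ be a boundary torus of a manifold with a structure, let $(\gamma,f)$ be a basis of $\pi_1T$, and let $\ell\neq0$ and $\theta$ be real numbers.
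\begin{itemize}
\item $T$ is in \emph{loxodromic normal form} of type $(\ell,\theta)$ at latitude $\beta$ if $T=\C/\langle\gamma,f\rangle$ with $\gamma=\ell+i\theta$ and $f=2\pi i$, the developing map is $z\mapsto z\cdot p(0,\beta)$, and the manifold lies to the north.
\item $T$ is in \emph{elliptic normal form} of type $(\ell,\theta)$ if $T=\R^2/\langle\gamma,f\rangle$ with $\gamma=(\theta,\ell)$ and $f=(2\pi,0)$, the developing map is $(s,t)\mapsto(e^{is},e^{it})/\sqrt2\in\Sp^3\subset\C^2$, and the manifold lies on the side $|z_1|\leq|z_2|$.
\end{itemize}
The sign of $\ell$ is immaterial. It is changed by the inversion in $\Sp^2$ in the first case, and by $z_2\mapsto\bar z_2$ in the second.

Let $r_0$ be given by $\sinh r_0=1$.

\begin{lemma}\label{twisted}
Let $\Sigma$ be a compact connected oriented hyperbolic surface with oriented boundary curves $\gamma_1,\dots,\gamma_r$. Suppose that each $\gamma_i$ is

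{\rm(a)} a geodesic of length $\ell_i$, or

{\rm(b)} the curve left by removing a collar of width $r_0$ of a geodesic boundary of length $\ell_i$, or

{\rm(c)} the curve left by removing the disc of radius $r_0$ about a cone point of angle $\ell_i$.

\noindent If $\theta_1+\dots+\theta_r=0$, then $\Sigma\times\Sp^1$ has a structure whose $i$-th boundary torus is in normal form of type $(\ell_i,\theta_i)$ for the basis $(\gamma_i,\Sp^1)$. The form is loxodromic at latitude $0$ in case {\rm(a)}, loxodromic at latitude $\pi/4$ in case {\rm(b)}, and elliptic in case {\rm(c)}.
\end{lemma}

\begin{proof}
The complement of a round circle in $\Sp^3$ is conformal to $\Hy^2\times\R/2\pi\Z$. Choose a closed $1$-form $\eta$ on $\Sigma$ with period $\theta_i$ on $\gamma_i$. Let $d$ be the developing map of $\Sigma$, and develop $\Sigma\times\R/2\pi\Z$ by $(y,u)\mapsto(d(y),u+\int^y\eta)$.

If the circle is the vertical axis of $E$, the points of latitude $\beta$ lie at distance $r$ from the geodesic $h=0$ of $\Hy^2$, where $\sinh r=\tan\beta$. If the circle is $z_1=0$, the distance $r$ from the point $z_2=0$ of $\Hy^2$ satisfies $\sinh r=|z_2|/|z_1|$. This gives the stated forms.
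\end{proof}

\subsection{Opening the cusps}\label{cusps}
The main references for this subsection are \cite[Chapter 5]{Th1} and \cite{NZ}.

Let $X$ be a compact oriented manifold with toral boundary and hyperbolic interior, and let $\rho_0$ be the holonomy of the complete metric. Choose a basis $(\sigma,\tau)$ of each boundary torus $T$. \emph{Cusp coordinates} at $T$ are positively oriented upper half-space coordinates $(x,h)$ in which $\sigma$ and $\tau$ act by $x\mapsto x+1$ and $x\mapsto x+\zeta_T$. Here $\zeta_T\notin\R$. We write $y=\Im x$.

Thurston's deformation theorem gives representations $\rho_{\bf w}\colon\pi_1X\to{\rm PSL}_2(\C)\subset G$, defined for small ${\bf w}=(w_T)_T$ and tending to $\rho_0$ as ${\bf w}\to0$. It also gives holomorphic functions $\zeta_T({\bf w})$ with $\zeta_T(0)=\zeta_T$. When $w_T\ne0$, the elements $\rho_{\bf w}(\sigma)$ and $\rho_{\bf w}(\tau)$ have complex lengths $w_T$ and $w_T\zeta_T({\bf w})$ along a common oriented axis.

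Fix $T$, put $w=w_T$, and assume $\Re w>0$. Let $B$ be the real linear map of $\C$ with $B(1)=1$ and $B(\zeta_T)=\zeta_T({\bf w})$. Define $\Psi\colon\C\times\R\to E$ by
$$\Psi(x,h)=(wB(x))\cdot p(0,|w|h).$$
It intertwines the translations by $1$ and $\zeta_T$ with the actions of $w$ and $w\zeta_T({\bf w})$. By \eqref{lambda},
\begin{equation}\label{Psi}
\Psi(x,h)=(tw)\cdot p(\nu y,|w|h),\qquad \nu=\frac{|w|^2}{\Re w}\,\frac{\Im\zeta_T({\bf w})}{\Im\zeta_T}>0,
\end{equation}
where $t-\Re x$ is a constant multiple of $y$.

\begin{lemma}\label{open}
There are $g_{\bf w}\in G$ such that, in cusp coordinates, $g_{\bf w}\Psi$ intertwines $\rho_0|\pi_1T$ with $\rho_{\bf w}|\pi_1T$ and tends to the identity, in $C^1$ on compact subsets of $\C\times\R$, as ${\bf w}\to0$.
\end{lemma}

\begin{proof}
Both fixed points of $\rho_{\bf w}(\sigma)$ tend to $\infty$. After a conjugation tending to the identity, $\rho_{\bf w}(\sigma)$ is $x\mapsto e^wx+b$ with $b\to1$. After another one, $b=(e^w-1)/w$. The similarity $\kappa(x,h)=(1+wx,|w|h)$ now conjugates $\rho_{\bf w}(\sigma)$ and $\rho_{\bf w}(\tau)$ to the actions of $w$ and $w\zeta_T({\bf w})$. Finally,
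$$\kappa^{-1}\Psi(x,h)=\left(\frac{e^{wB(x)}\cos(|w|h)-1}{w},\ |e^{wB(x)}|\,\frac{\sin(|w|h)}{|w|}\right)$$
tends to the identity.
\end{proof}

\section{Coordinated mixed manifolds and their finite coverings}\label{3}

\subsection{Coordinates}\label{coordinates}
A properly embedded two-sided surface in a hyperbolic piece is \emph{quasi-Fuchsian} if each component is $\pi_1$-injective and its group is quasi-Fuchsian, with only peripheral parabolics. Let $N$ be an oriented mixed manifold and let $\phi\colon\pi_1N\to\Z$ be an epimorphism. Call $(N,\phi)$ \emph{admissible} if

(i) each Seifert piece is a product $F\times\Sp^1$, where $F$ has genus at least $2$;

(ii) $\phi$ is non-zero on each JSJ torus and on the fiber of each Seifert piece;

(iii) on each hyperbolic piece, $\phi$ is dual to an oriented quasi-Fuchsian surface.

On each JSJ torus $T$ of an admissible pair, choose a basis $(\sigma,\tau)$ with $\phi(\sigma)=0$ and $\phi(\tau)=m_T>0$. We attach a \emph{modulus} $\zeta$ to each side of $T$. On a hyperbolic side it is the number $\zeta_T$ of \S\ref{cusps}. On a Seifert side it is the rational number such that the fiber is proportional to $\tau-\zeta\sigma$.

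Two hyperbolic sides induce opposite orientations on $T$, so their moduli lie in opposite half-planes. Two Seifert sides have different fibers, and so different moduli. Changing the sign of $\sigma$ if necessary, we may therefore name the two moduli $\zeta^+_T$ and $\zeta^-_T$ so that:
\begin{itemize}
\item $\Im\zeta_T^+>0>\Im\zeta_T^-$ if both sides are hyperbolic;
\item $\Im\zeta_T^+>0$ and $\zeta_T^-\in\Q$ if one side is hyperbolic;
\item $\zeta_T^+\neq\zeta_T^-$ are rational if neither side is hyperbolic.
\end{itemize}

\subsection{Constructions of finite coverings}
The next lemma is a standard argument; compare \cite{CL}.

\begin{lemma}\label{surface}
Let $X$ be a hyperbolic piece. Let $\phi\in H^1(X;\Z)$ be a non-fibered class which is non-zero on every boundary torus. Then $\phi$ is dual to an oriented quasi-Fuchsian surface.
\end{lemma}

\begin{proof}
Consider the oriented surfaces dual to $\phi$ which minimize the Thurston norm and whose components have negative Euler characteristic. They are incompressible, hence also boundary incompressible, and they meet every boundary torus. Their numbers of boundary curves are bounded. Choose one, $S$, with as many boundary curves as possible.

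Suppose that an essential non-peripheral loop of $S$ is freely homotopic into $\partial X$. Since $S$ is incompressible and boundary incompressible, the homotopy can be arranged to meet $S$ only in essential circles. Take the last circle that is non-peripheral in $S$. It is joined to $\partial X\setminus\partial S$ by a singular annulus in $X$ cut along $S$. The annulus theorem \cite{JS} gives an embedded annulus, with interior disjoint from $S$, from an essential non-peripheral curve of $S$ to $\partial X\setminus\partial S$. Surgery of $S$ along it preserves the homology class and the Euler characteristic. It leaves all components with negative Euler characteristic, and it adds two boundary curves. This contradicts the choice of $S$.

Thus $S$ has no accidental parabolics. By the theorem of Thurston and Bonahon \cite{Th1,Bo}, each component $S'$ is quasi-Fuchsian or a virtual fiber. In the second case $X$ cut along $S'$ consists of $I$-bundles \cite[Chapter 11]{He}, and all the other components are parallel to $S'$. Then $\phi$ is a non-zero multiple of the class of $S'$, so $S'$ is non-separating and is a fiber. This is excluded.
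\end{proof}

\begin{lemma}\label{admissible}
Every closed mixed manifold has a finite covering $N$ with an epimorphism $\phi$ such that $(N,\phi)$ is admissible.
\end{lemma}

\begin{proof}
We use three known facts.
\begin{itemize}
\item Mixed manifolds virtually fiber over the circle \cite{PW}.
\item A cusped hyperbolic manifold has a finite covering containing a closed non-separating surface \cite{CLR}.
\item Given finite coverings of the JSJ pieces, some finite covering of the manifold restricts over each piece to coverings of the given one \cite[Theorem A]{WZ}.
\end{itemize}
They give a finite covering $N$ which satisfies (i), has a fibered class $\phi_0$, and has on each hyperbolic piece $X$ a non-zero rational class $\psi_X$ vanishing on $\partial X$. (Twisted $I$-bundles over the Klein bottle lift to collars of JSJ tori, and the three properties persist in further coverings.) The kernel of $\phi_0$ is a surface group of genus at least $2$ and contains no $\Z^2$. Hence $\phi_0$ satisfies (ii).

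We claim that $\phi_0|X+t_X\psi_X$ is not fibered for some $t_X\in\Q$. If $\phi_0|X$ is not fibered, take $t_X=0$. Otherwise it lies in the open cone over a top-dimensional face of the Thurston norm ball, a rational polyhedron \cite{Th2}. The norm is linear on this cone and is non-degenerate, so the cone contains no line. The line $\phi_0|X+t\psi_X$ therefore meets the boundary of the cone at a rational value of $t$. Classes on this boundary are not fibered.

Extend each $\psi_X$ by zero to $N$. Let $\phi$ be the primitive integral multiple of $\phi_0+\sum t_X\psi_X$ with positive coefficient. It satisfies (ii), and it satisfies (iii) by Lemma \ref{surface}.
\end{proof}

Fix an admissible pair. Orient the fiber $f_V$ of each Seifert piece $V$ so that $e_V=\phi(f_V)>0$. Let $q_0$ be a common multiple of all the $m_T$ and $e_V$. \emph{From now on $q$ is a multiple of $q_0$, and $n=n_T=q/m_T$.} Each torus of $N_q$ over $T$ has the basis $(\sigma,n\tau)$.

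\begin{lemma}\label{lift}
Each component of the preimage of $V$ in $N_q$ is a product $\Sigma\times\Sp^1$, where $\Sigma$ has genus at least $2$ and does not depend on $q$. On a boundary torus, $\partial\Sigma$ represents $\pm\sigma$ and the circle factor represents $f=n(\tau-\zeta\sigma)$, where $\zeta$ is the modulus of that side.
\end{lemma}

\begin{proof}
Represent $\phi|V$ by a map to the circle which is a covering of degree $e_V$ on each fiber. A level surface is horizontal, so its components $\Sigma$ cover $F$. The return map along the fibers has order dividing $e_V$, hence dividing $q$. So the preimage of $V$ is the product of this level surface with a circle. The circle is proportional to the fiber and has $\phi$-value $q$.
\end{proof}

\section{Proof of the main results}\label{4}

\subsection{Local structures on the Seifert pieces}
The condition $\sum\theta_i=0$ of Lemma \ref{twisted} can be violated slightly if the holonomy is allowed to leave the stabilizer of a circle. This is the phenomenon discovered in \cite{GLT,Kui,K1,Lu}. It replaces the Milnor--Wood inequality used in \cite{DW}, and we prove the version that we need.

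\begin{lemma}\label{pants}
Let $P$ be a pair of pants. There is $\delta_0>0$ such that, whenever $|\delta|\le\delta_0$, the manifold $P\times\Sp^1$ has a structure whose boundary tori are in loxodromic normal form at latitude $0$, of types $(\ell_k,\theta_k)$ with $\theta_1+\theta_2+\theta_3=\delta$.
\end{lemma}

\begin{proof}
Start with the structure of Lemma \ref{twisted} for geodesic boundary and $(\theta_1,\theta_2,\theta_3)=(1,1,-2)$. Its holonomy is trivial on $\Sp^1$, and sends the boundary curves of $P$ to $A_0$, $B_0$ and $(A_0B_0)^{-1}$.

Suppose that $\ell\ne0$ and $\theta\notin\pi\Z$. An element of $G$ close to the action of $\ell+i\theta$ is conjugate, by an element close to the identity, to the action of a nearby number $\ell'+i\theta'$ which depends continuously on it. To see this, first move its fixed points to $0$ and $\infty$, and then make its rotation axis vertical. By Lemma \ref{ET}, every $(A,B)$ in a connected neighbourhood $\mathcal U$ of $(A_0,B_0)$ therefore defines a structure with boundary in loxodromic normal form. The sum $\delta=\theta_1+\theta_2+\theta_3$ is continuous on $\mathcal U$ and vanishes at $(A_0,B_0)$.

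The pairs $(A,B)$ with no common fixed vector in the Lie algebra $\mathfrak g$ form a non-empty Zariski open set, so $\mathcal U$ contains one. For this pair, the differential of $(g,g')\mapsto gAg^{-1}g'Bg'^{-1}$ at $(1,1)$ has image
$$(1-\Ad A)\mathfrak g+\Ad A\,(1-\Ad B)\mathfrak g.$$
A vector orthogonal to this image for the Killing form is fixed by $A$ and $B$. So the differential is onto, and $\theta_3$ can be varied while $\theta_1$ and $\theta_2$ stay fixed. Thus $\delta$ is not constant, and its range contains an interval with end point $0$. Reversing the circle factor and composing with $(x,h)\mapsto(\bar x,h)$ changes the sign of $\delta$.
\end{proof}

\begin{proposition}\label{seifert}
Let $\Sigma$ be a compact connected surface of genus at least $2$ with $r\geq1$ boundary curves. There is $\e_0>0$ with the following property. If $0<|\ell_i|<\e_0$ and $|\theta_i|<\e_0$ for $i=1,\dots,r$, then $\Sigma\times\Sp^1$ has a structure whose $i$-th boundary torus is in normal form of type $(\ell_i,\theta_i)$. For each $i$ one can prescribe whether this form is elliptic, or loxodromic at latitude $\pi/4$.
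\end{proposition}

\begin{proof}
Reversing a boundary curve changes the signs of $\ell_i$ and $\theta_i$, so we may use the boundary orientation. Choose a pair of pants $P$ in the interior of $\Sigma$ with connected complement $\Sigma'$. If $r\e_0\leq\delta_0$, Lemma \ref{pants} gives a structure on $P\times\Sp^1$ of types $(\ell'_k,\theta'_k)$ with $\sum\theta'_k=\sum\theta_i$.

Using a pants decomposition, give $\Sigma'$ a hyperbolic metric with geodesic boundary of lengths $|\ell_k'|$ along $\partial P$. In place of the $i$-th curve of $\partial\Sigma$, put a cone point of angle $|\ell_i|$ or a geodesic of length $|\ell_i|$, as prescribed. If $\e_0$ is small, the collar lemma \cite{Bu,DP} shows that the $r_0$-neighbourhoods of these points and geodesics are embedded, pairwise disjoint, and disjoint from $\partial P$. Remove them, and apply Lemma \ref{twisted} with the numbers $\theta_i$ and $-\theta'_k$, whose sum is zero.

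The surfaces $P$ and $\Sigma'$ induce opposite orientations on $\partial P$. So the two structures have the same normal forms along $\partial P\times\Sp^1$. The reflection $h\mapsto-h$ puts them on opposite sides, and they glue to a structure on $\Sigma\times\Sp^1$.
\end{proof}

\subsection{Local structures on the hyperbolic pieces}
We first describe the curves produced by grafting. Let $a,a'>0$. In the $(\lambda,\beta)$-plane, mark points on the axis $\beta=0$ whose consecutive distances are alternately $a$ and $a'$. Start with a line $\beta=\beta_0>0$, traversed eastward. Near each marked point insert the same number $K\geq1$ of clockwise ellipses. Each ellipse is tangent to the line at its top, surrounds the marked point, and lies in the $\e$-disc about that point. We require invariance under translation by the \emph{period} $a+a'$.

We call the result an \emph{$\e$-looped curve with gaps $(a,a')$}, and regard it as an immersed curve in $\Sp^2$ by means of $p$. Its \emph{outer side} is its left side, that is, north of the line and outside the ellipses. The other side is its \emph{inner side}.

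\begin{proposition}\label{hyperbolic}
Let $X$ be a hyperbolic piece of $N$ and let $X_q$ be its preimage in $N_q$. Let ${\bf w}={\bf w}(q)$ be parameters such that each $qw_T$ converges to a number with positive real part. Let $j=j(q)$ be multiples of $q_0$ such that $\xi_q=j/q$ converges in $(0,1)$. For a boundary torus $T$ of $X$, define real numbers $t_0$ and $L$ by
$$nw_T\zeta_T({\bf w})=t_0w_T+iL.$$
Then, for every $\e>0$ and all large $q$, the manifold $X_q$ has a structure with the following properties on each boundary torus over $T$.

{\rm(1)} The developing map of the torus is $(t,s)\mapsto(tw_T)\cdot c(s)$, where $c$ is an $\e$-looped curve with gaps $(\xi_q|L|,(1-\xi_q)|L|)$. The manifold lies on the inner side of $c$.

{\rm(2)} The class $\sigma$ acts by $(t,s)\mapsto(t+1,s)$. The class $n\tau$ adds $t_0$ to $t$ and advances $c$ by one period, eastward if $L>0$ and westward if $L<0$.
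\end{proposition}

\begin{proof}
Let $S$ be a quasi-Fuchsian surface dual to $\phi|X$. View it as a properly embedded surface in the complete manifold. Its ends have slope $\sigma$, so we may assume that high in each cusp it lifts to vertical half-planes $y={\rm const}$.

\emph{Step 1: the lifts of $S$.} The infinite cyclic covering of $X$ contains lifts $S_k$ of $S$, for $k\in\Z$, and each of them separates. Each boundary component over $T$ is an annulus $\C/\langle\sigma\rangle$. It meets $S_k$ in a finite non-empty family of curves $y={\rm const}$, which we call a \emph{cluster}. Translation by $\tau$ changes $k$ by $m_T$, and there are finitely many such annuli. Hence the diameters of the clusters in the $y$-direction are bounded by a constant $R$.

Since $m_T$ divides $j$ and $q$, the clusters of $S_0$, $S_j$ and $S_q$ on a given annulus are translates of each other. In particular they have the same number $K$ of curves.

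\emph{Step 2: the grafting block.} Let $S'$ be a component of $S$, with group $\Gamma$ and limit set $\Lambda$. The Kleinian manifold of $\Gamma$ is a product with the lift of $S'$ as a level surface \cite{Ma}. Its double is $(\Sp^3\setminus\Lambda)/\Gamma$. So this double is $S'\times\Sp^1$, with a structure whose holonomy is trivial on $\Sp^1$. A neighbourhood of $S'$ in it is identified with a neighbourhood of $S'$ in the complete manifold.

Consider an end of $S'$, lying in the half-plane $y=y_i$. For large $H$ the region
$$\{(x,h)\in\C\times\R:\ (y-y_i)^2+h^2>H^2\}/\langle\sigma\rangle$$
embeds in $(\Sp^3\setminus\Lambda)/\Gamma$. The regions of the different ends are disjoint and have compact complement, because $\Gamma$ is geometrically finite \cite{Bow}. For large $H$ each of them meets $S'$ only in the part $h>H$ of the corresponding end.

Fix such an $H>R$, valid for all components. Let $Y$ be the disjoint union of these compact complements. Realize $X$ as the complement of the cusps $h>H$, and truncate $S$ accordingly. Then $Y=S\times\Sp^1$, and $S$ is properly embedded in both $X$ and $Y$. The boundaries of $X$ and $Y$ are tangent along $\partial S$. None of these data depends on $q$.

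\emph{Step 3: grafting the complete structure.} Cut $X_q$ along the images of $S_0$ and $S_j$, and insert at each place a copy of $Y$ cut along $S$. The inserted blocks are products, and the circle factor of $Y$ has trivial holonomy. So the result is diffeomorphic to $X_q$, by a diffeomorphism which preserves the holonomy.

In cusp coordinates, a boundary torus now develops to the product of the real $x$-axis with a curve $c_0$ in the $(y,h)$-plane. This curve is the line $h=H$, with a clockwise circle of radius $H$ and centre $(y_i,0)$ inserted for each curve $y=y_i$ of a grafted cluster. The manifold lies below the line and inside the circles. The classes $\sigma$ and $n\tau$ act by the translations by $1$ and $n\zeta_T$.

In one grafted cluster choose a curve $y=y_1$ and mark the point $(y_1,0)$. Mark the corresponding points in the other grafted clusters, which are its translates. Since $H>R$, all the circles of a cluster surround its marked point. The gaps between marked points are the fractions $\xi_q$ and $1-\xi_q$ of the period $n|\Im\zeta_T|$.

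\emph{Step 4: deformation.} We have ${\bf w}\to0$. By Lemmas \ref{ET} and \ref{open}, for large $q$ there is a structure on $X$ with holonomy $\rho_{\bf w}$, close to the complete one. Near each boundary torus its developing map is the old one followed by $g_{\bf w}\Psi$.

Apply Lemma \ref{ET} again, to $Y$. Use the representation which is $\rho_{\bf w}$ on each $\pi_1S'$ and is trivial on $\Sp^1$. Near $S$ prescribe the new developing map of $X$. Near $\partial Y$ prescribe the old developing map followed by $g_{\bf w}\Psi$. These prescriptions agree near $\partial S$, and they converge to the old developing map.

The new structures on $X$ and $Y$ agree near $S$, so Step 3 can be repeated with them. After composition with $g_{\bf w}^{-1}$, a boundary torus develops by $\Psi$ applied to $\R\times c_0$. By \eqref{Psi} this has the form (1), where $c$ is the image of $c_0$ under $(y,h)\mapsto(\nu y,|w_T|h)$. By \eqref{lambda}, the period of $c$ is $\nu n|\Im\zeta_T|=|L|$. Both $\nu$ and $|w_T|$ are $O(1/q)$, so $c$ is $\e$-looped for large $q$. Property (2) is the equivariance of $\Psi$.
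\end{proof}

\subsection{Filling the gap between two pieces}
A \emph{strip} is a copy $A$ of $\R\times[0,1]$, with its unit translation $\vartheta$ and a local homeomorphism $d\colon A\to\Sp^2$, such that $d\circ\vartheta$ is $d$ followed by a rotation about the vertical axis.

\begin{lemma}\label{strip}
{\rm(1)} Let $a,a',b,b'$ be positive numbers with
$$a<2\pi,\qquad b<2\pi,\qquad a'+b'<2\pi,\qquad a+a'+b+b'=4\pi.$$
Let $c^+$ and $c^-$ be $\e$-looped curves with gaps $(a,a')$ and $(b,b')$. If $\e$ is small, then, after a rotation of $c^-$, there is a strip whose boundary lines develop to $c^+$ and $c^-$ and which lies on their outer sides. The translation $\vartheta$ advances $c^+$ by one period eastward and $c^-$ by one period westward.

{\rm(2)} Let $c^+$ be an $\e$-looped curve with gaps $(a,a')$, where $a+a'=2\pi$. If $\e$ is small, there is a strip bounded by $c^+$ and the circle of latitude $\pi/4$. It lies on the outer side of $c^+$ and to the south of the circle, and $\vartheta$ advances both by $2\pi$ eastward.

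In both cases the bound on $\e$ is uniform on compact sets of admissible gaps.
\end{lemma}

\begin{proof}
We first build a surface from closed hemispheres, by gluing northern ones to southern ones along arcs of the equator. Let $K^\pm$ be the number of ellipses at each marked point of $c^\pm$.

(1) Put $u=(2\pi-a'-b')/2>0$. Consider the points of the equator with the following longitudes modulo $2\pi$:
$$\begin{array}{lll}
P_0=0,& P_1=a',& P_2=a'+a,\\
Q_0=a'+u+b',\quad& Q_1=a'+u,\quad& Q_2=a'+u-b.
\end{array}$$
Since $a+a'\equiv-(b+b')$ modulo $2\pi$, the rotation by $a+a'$ sends $P_0$ to $P_2$ and $Q_0$ to $Q_2$. We denote an arc by its end points, in eastward order.

Regard a northern hemisphere $\mathcal N$ as a quadrilateral with sides
$$P_0P_1,\quad P_1Q_1,\quad Q_1Q_0,\quad Q_0P_0,\qquad\text{of lengths } a',\ u,\ b',\ u.$$
Regard a southern hemisphere $\mathcal S$ as a quadrilateral with sides
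$$P_1Q_1,\quad Q_1Q_2,\quad Q_2P_2,\quad P_2P_1,\qquad\text{of lengths } u,\ 2\pi-b,\ u,\ 2\pi-a.$$
In each case the lengths add up to $2\pi$. Glue $\mathcal N$ to $\mathcal S$ along $P_1Q_1$. Then glue the side $Q_0P_0$ of $\mathcal N$ to the side $Q_2P_2$ of $\mathcal S$ by the rotation. The result is an annulus.

To the side $P_2P_1$ of $\mathcal S$ attach a chain of $2K^+-1$ hemispheres, alternately northern and southern, and regarded as bigons with vertices $P_1$ and $P_2$. Consecutive ones are glued alternately along $P_1P_2$ and $P_2P_1$. The last one is northern, and its side $P_1P_2$, of length $a$, is free. In the same way attach $2K^--1$ hemispheres to the side $Q_1Q_2$ of $\mathcal S$. This leaves free a side $Q_2Q_1$ of length $b$.

We obtain an annulus $A_0$ with no interior vertices, whose universal covering is a strip. One boundary component has edges of lengths $a'$ and $a$, and two vertices of angle $(2K^++1)\pi$. The other has edges of lengths $b'$ and $b$, and two vertices of angle $(2K^-+1)\pi$. Every boundary edge borders a northern hemisphere. The deck transformation advances the first component eastward, through $P_0,P_1,P_2$, and the second westward, through $Q_0,Q_1,Q_2$.

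Rotate the strip and $c^-$ so that the marked points of $c^\pm$ are the images of the corresponding vertices. Take $\e$ less than one tenth of the minimum of $1$ and the lengths of all sides of all the cells. Away from the vertices, $c^+$ lifts to arcs parallel to the boundary edges. Near a marked point, the polar angle of $c^+$ about this point, in the $(\lambda,\beta)$-plane, is strictly decreasing. Indeed, this holds on the line and on each ellipse surrounding the point. The angle decreases from a value less than $\pi$ to a value greater than $-2K^+\pi$. So this part of $c^+$ lifts to a radial graph in the sector of angle $(2K^++1)\pi$ at the vertex.

Hence $c^+$ lifts to a simple closed curve of $A_0$ which cuts off a thin boundary collar, and the collar is on its inner side. The same is true of $c^-$, and the two collars are disjoint. Remove them and take the universal covering.

(2) Take a northern hemisphere with vertices $P_0=0$ and $P_1=a'$, and remove its polar cap $\beta>\pi/4$. To its side $P_1P_0$, of length $a$, attach a chain of $2K^+$ hemispheres as above, starting with a southern one. The last one is northern and has the free side $P_1P_0$. Both vertices have angle $(2K^++1)\pi$. Lift $c^+$ and remove a collar as before.
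\end{proof}

\subsection{From local to global}

\begin{proof}[Proof of Theorem \ref{cyclic}]
Let $(N,\phi)$ be given by Lemma \ref{admissible}, with the coordinates of \S\ref{coordinates}. Let $k_T\in\{0,1,2\}$ be the number of hyperbolic sides of a JSJ torus $T$.

We first choose the parameters. Introduce one variable $w_T$ for each $T$ with $k_T>0$, and use it as the deformation parameter on each hyperbolic side of $T$. The moduli become holomorphic functions $\zeta_T^\pm({\bf w})$, which are constant on Seifert sides. Consider the system
\begin{equation}\label{match}
n_Tw_T\left(\zeta_T^+({\bf w})-\zeta_T^-({\bf w})\right)=2\pi i\,k_T\qquad(k_T>0).
\end{equation}
The map ${\bf w}\mapsto\big(w_T(\zeta_T^+({\bf w})-\zeta^-_T({\bf w}))\big)_T$ has invertible differential at $0$, and $n_T=q/m_T$. So for large $q$ the inverse function theorem gives a solution with
$$qw_T\longrightarrow\frac{2\pi i\,k_Tm_T}{\zeta_T^+-\zeta_T^-}.$$
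The limit has positive real part, because $\Im(\zeta_T^+-\zeta_T^-)>0$.

Fix $T$ with $k_T>0$ and drop it from the notation. By \eqref{match} we can write
$$nw\zeta^\pm({\bf w})=t_0w+iL^\pm,\qquad L^+-L^-=2\pi k,$$
with the same $t_0$ on both sides. By \eqref{lambda}, $L^\pm$ is $\Im\zeta^\pm({\bf w})$ multiplied by a positive factor common to the two sides. If $k=1$, then $L^-=0$ and $L^+=2\pi$. If $k=2$, then $L^+$ and $-L^-$ are positive with sum $4\pi$, and they converge to numbers in $(0,4\pi)$.

Choose $\xi\in(1/2,1)$ so close to $1/2$ that $\xi\lim|L^\pm|<2\pi$ for every torus with $k=2$. Choose multiples $j$ of $q_0$ with $\xi_q=j/q\to\xi$. For large $q$, give the hyperbolic pieces of $N_q$ the structures of Proposition \ref{hyperbolic}.

Suppose that $(A,\vartheta,d)$ is a strip with rotation angle $L^+$. Let $Z$ be the quotient of $\R\times A$ by
$$\sigma(t,y)=(t+1,y),\qquad n\tau(t,y)=(t+t_0,\vartheta y).$$
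It is the product of a torus and an interval. The map $(t,y)\mapsto(tw)\cdot d(y)$ defines a structure on $Z$, in which $\sigma$ and $n\tau$ have holonomy $w$ and $t_0w+iL^+$. We now treat each torus of $N_q$ over $T$.

\emph{First case: two hyperbolic sides.} The gaps of the two looped curves are
$$a=\xi_qL^+,\quad a'=(1-\xi_q)L^+,\quad b=\xi_q|L^-|,\quad b'=(1-\xi_q)|L^-|.$$
Their sum is $4\pi$, and $a'+b'=4\pi(1-\xi_q)$. By the choice of $\xi$, they converge to numbers satisfying the hypotheses of Lemma \ref{strip}(1). For large $q$ the lemma gives a strip. The rotation of $c^-$ that it requires commutes with the action of $\C$, and we apply it to the developing map of that side.

By Proposition \ref{hyperbolic}, the two boundary tori of $Z$ have the same developing maps as the boundary tori of the two pieces, with the same actions of $\sigma$ and $n\tau$. The pieces lie on the inner sides and $Z$ lies on the outer sides. So $Z$ can be glued to both.

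\emph{Second case: one hyperbolic side.} Use Lemma \ref{strip}(2), and glue $Z$ to the hyperbolic piece in the same way. The other boundary torus of $Z$ develops by $z\mapsto z\cdot p(0,\pi/4)$, and $Z$ lies to its south. On this torus, $\sigma$ and $n\tau$ are the translations of $z$ by $w$ and by $t_0w+2\pi i=nw\zeta^+({\bf w})$. By \eqref{match}, the Seifert fiber $f=n(\tau-\zeta^-\sigma)$ of Lemma \ref{lift} is the translation by $2\pi i$.

Hence $Z$ can be glued to the Seifert piece, provided that the latter is in loxodromic normal form at latitude $\pi/4$, of type $(\Re w,\Im w)$ for the basis $(\sigma,f)$.

\emph{Third case: no hyperbolic side.} The two fibers satisfy $f^-=f^++\mu\sigma$, where $\mu=n(\zeta^+-\zeta^-)$ is a non-zero integer proportional to $q$. Identify the torus with a quotient of $\R^2$ by
$$f^+=(2\pi,0),\qquad f^-=(0,2\pi),\qquad \sigma=(-2\pi/\mu,\,2\pi/\mu).$$
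Require elliptic normal forms, of type $(2\pi/\mu,-2\pi/\mu)$ for $(\sigma,f^+)$ on the $+$ side, and of type $(-2\pi/\mu,2\pi/\mu)$ for $(\sigma,f^-)$ on the $-$ side. After exchanging $z_1$ and $z_2$ on the $-$ side, the two developing maps agree and the pieces lie on opposite sides. So they can be glued.

All the types required in the second and third cases are $O(1/q)$, and have non-zero first entry. By Lemma \ref{lift}, the Seifert pieces of $N_q$ are products $\Sigma\times\Sp^1$ with $\Sigma$ in a finite list independent of $q$. For large $q$, Proposition \ref{seifert} therefore provides structures on them with all the required normal forms.

Every gluing that we have made respects the classes $\sigma$ and $n\tau$. So the resulting closed conformally flat manifold is diffeomorphic to $N_q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the covering $N_q$ of Theorem \ref{cyclic}.
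\end{proof}

\begin{proof}[Proof of Corollary \ref{prime}]
A finite covering of a Nil or Sol manifold has the same geometry, and is not conformally flat by \cite{Go1}. Let $M$ be any other closed prime manifold. If it is mixed, apply Theorem \ref{main}. If it is modelled on one of the five conformally flat geometries, there is nothing to prove. Otherwise, by geometrization, it is an $\widetilde{\rm SL}_2$-manifold or a non-geometric graph manifold. It then has a Haken finite covering with non-solvable fundamental group and no hyperbolic piece, and Kapovich's theorem applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sum}]
Let $M_1,\dots,M_r$ be the prime summands of $M$. By Corollary \ref{prime}, each has a conformally flat finite covering $M'_i$, which we may take to be regular. Consider the kernel of $\pi_1M\to\prod_i\pi_1M_i/\pi_1M_i'$. The corresponding finite covering of $M$ is a connected sum of copies of the $M_i'$ and of $\Sp^2\times\Sp^1$. It is conformally flat by \cite{Kul}.
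\end{proof}

\end{document}
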